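# Uniformly bounded representations of rank one groups and von Neumann algebras of their lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare lattices in $F_{4(-20)}$ and in $Sp(n,1)$ through the norms of their uniformly bounded representations. We show that $F_{4(-20)}$ has property (T) for representations of norm at most $50$, whereas $Sp(n,1)$, $3\le n\le 13$, does not. It follows that the von Neumann algebra of a lattice in $F_{4(-20)}$ does not embed, with any index, into that of a discrete subgroup of $Sp(13,1)$. We also separate lattices in $F_{4(-20)}$ and $Sp(11,1)$, which share the Cowling–Haagerup constant $21$, up to von Neumann equivalence. This completes the classification of rank one lattices with property (T) under that relation.

## 1. Introduction

The von Neumann algebra $\mathrm{VN}(\Gamma)$ of a lattice in a simple Lie group $G$ retains information about $G$. A classical instance is the theorem of Cowling and Haagerup [CH]. Their constant $\Lambda_{cb}(\Gamma)$ is monotone under embeddings of group von Neumann algebras, and it equals $2n-1$ for $G=Sp(n,1)$ and $21$ for $G=F_{4(-20)}$. It therefore separates the rank one groups with property (T), except for the pair $Sp(11,1)$, $F_{4(-20)}$.

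This pair can be separated in two settings. Gaboriau's theorem on $\ell^2$-Betti numbers [Ga] does so up to measure equivalence. A recent preprint [OA] describes the bifinite bimodules of these factors, which does so up to isomorphism and finite index. Neither statement covers embeddings of infinite index. Nor does either cover *von Neumann equivalence*, the common generalization of measure equivalence and $W^*$-equivalence due to Ishan, Peterson and Ruth [IPR]. Since $\Lambda_{cb}$ is invariant under von Neumann equivalence [Is, Ba], the exceptional pair is the one remaining case in the classification of these lattices. We settle it in Theorem 5.3.

We also prove a rigidity theorem for embeddings, Theorem 5.1. Let $\Gamma$ be a lattice in $F_{4(-20)}$, and let a discrete subgroup $\Gamma'$ of $Sp(13,1)$ act on a tracial von Neumann algebra $B$. Then every homomorphic image of $\Gamma$ in the unitary group of $B\rtimes\Gamma'$ intertwines into $B$. In particular $\mathrm{VN}(\Gamma)$ does not embed into the algebra of a lattice in $Sp(n,1)$ for $n\le13$. The Cowling–Haagerup constant gives this for $n\le10$. We do not decide the case $n\ge14$.

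Our invariant is Vergara's constant $c_{ub}$ [Ve], the norm at which property (T) fails for uniformly bounded representations. We prove
$$c_{ub}(Sp(n,1))<4n-2\quad(n\ge3),\qquad c_{ub}(F_{4(-20)})\ge 50 .$$
The second inequality contradicts the bound $c_{ub}\le\Lambda_{cb}$ stated in [Ve]; see Remark 4.5.

Section 2 fixes notation. In Section 3 we estimate the norms of Cowling's representations of $Sp(n,1)$ near the trivial representation. In Section 4 we reduce the lower bound for $F_{4(-20)}$ to an explicit $7\times7$ matrix. The applications to embeddings and to von Neumann equivalence occupy Subsections 5.1 and 5.2.

## 2. Preliminaries and notation

### 2.1. Uniformly bounded representations

Representations act on Hilbert spaces and are strongly continuous. We write $|\pi|=\sup_g\|\pi(g)\|$, and call $\pi$ *mixing* if its coefficients vanish at infinity. A group has *property* $(T)_c$ if every representation with $|\pi|\le c$ that has almost invariant vectors has a nonzero invariant vector. The infimum of the $c$ for which $(T)_c$ fails is $c_{ub}$. We use two permanence results of [Ve]:

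- **(V1)** A lattice has the same constant $c_{ub}$ as its ambient group.
- **(V2)** Von Neumann equivalent countable groups have the same constant $c_{ub}$.

Let $G$ be $PSp(n,1)$ or $F_{4(-20)}$, let $K$ be a maximal compact subgroup, and put $X=G/K$ and $o=K$. Fix a $K$-bi-invariant probability measure $\nu$ whose density is smooth, compactly supported and positive at the identity.

**Lemma 2.1.** *Let $|\pi|<\infty$ and $T=\pi(\nu)$. If $(y_i)$ is bounded and $Ty_i-y_i\to0$, then $\pi(g)y_i-y_i\to0$ uniformly on compact sets.*

*Proof.* The norm $\|y\|_\pi=\sup_g\|\pi(g)y\|$ is invariant and equivalent to the original one. For a probability measure $\nu'$, the variance identity in Hilbert space gives
$$\|\pi(\nu')y\|_\pi^2+|\pi|^{-2}\int\|\pi(g)y-\pi(\nu')y\|^2\,d\nu'(g)\le\|y\|_\pi^2 .$$
Hence $\int\|\pi(g)Ty_i-Ty_i\|^2d\nu(g)\to0$. The integrands are equicontinuous, so they tend to $0$ uniformly on $\operatorname{supp}\nu$. This is a generating neighbourhood of the identity. $\square$

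The parallelogram law shows in the same way that $\|\cdot\|_\pi$ is uniformly convex.

### 2.2. The boundary

We use the model of [CDKR]. Write $\partial X=N\cup\{\infty\}$, where $N=\mathfrak v\times\mathfrak z$, $\dim\mathfrak v=2m$ and $\dim\mathfrak z=q$. Here $(m,q)=(2n-2,3)$ or $(4,7)$, and we put $\rho=m+q$. The product is
$$(v,z)(v',z')=(v+v',\,z+z'+\tfrac12[v,v']),\qquad\langle[v,v'],z\rangle=\langle J_zv,v'\rangle,$$
where $J_z$ is skew and $J_z^2=-|z|^2$. Put
$$r=|v|^2/4,\qquad R=(r^2+|z|^2)^{1/2},\qquad\iota(r,z)=R^{-2}(r,-z).$$

The stabilizer of $\infty$ is the amenable group $P=MAN$. The group $N$ acts by left translations and $A$ by dilations. The group $M$ is $Sp(1)Sp(n-1)$ or $Spin(7)$, and it is transitive on the product of the unit spheres of $\mathfrak v$ and $\mathfrak z$. We have $G=P\cup P\sigma P$, where
$$\sigma(v,z)=R^{-2}\big((J_z-r)v,\,-z\big)$$
is an involution which commutes with $M$ and has Jacobian $R^{-2\rho}$.

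Write $f(v,z)=\int\hat f(v,\mu)e^{i\langle\mu,z\rangle}d\mu$. The left-invariant sub-Laplacian $L$ acts on $\hat f(\cdot,\mu)$ as
$$-\Delta_v+\tfrac14|\mu|^2|v|^2-i\langle J_\mu v,\nabla_v\rangle .$$
Its eigenvalues are $(2j+m)|\mu|$, $j\ge0$. We call the $j$th eigenspace *level $j$* and denote the projection onto it by $P_j$.

Extend $\langle v,\cdot\rangle$ linearly to $\mathfrak v_{\mathbb C}$, and put $\Omega=-iJ_{\mu/|\mu|}$. We need three standard facts on special Hermite expansions [Th].

- Level $0$ is spanned by $e^{-r|\mu|}$ times polynomials in the forms $\langle v,e\rangle$ with $\Omega e=e$.
- Let $\mathsf L_j$ be the Laguerre polynomial of degree $j$ and type $m$. The function $\langle v,e\rangle\mathsf L_j(2r|\mu|)e^{-r|\mu|}$ has level $j$ if $\Omega e=e$, and level $j+1$ if $\Omega e=-e$.
- At a fixed $\mu\neq0$, right convolution by a tempered kernel that is radial in $v$ is a scalar on each level.

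In Sections 3 and 4, $\Gamma$ is Euler's function and $(a)_j=a(a+1)\cdots(a+j-1)$.

## 3. Uniformly bounded representations of $Sp(n,1)$

In this section $G=PSp(n,1)$ with $n\ge3$.

**Theorem 3.1.** *For every $c>2n-1+2\sqrt{n(n-1)}$, the group $G$ has a mixing representation with almost invariant vectors and $|\pi|\le c$.*

The proof uses Cowling's realization of the spherical principal series. For $0<\epsilon<1$ put $s=\rho-\epsilon$ and
$$\pi_\epsilon(g)f=\mathrm{Jac}(g^{-1})^{\epsilon/2\rho}\,f\circ g^{-1},\qquad\theta_j=\frac{(m+2-\epsilon/2)_j}{(\epsilon/2-1)_j}.$$
Let $H_\epsilon$ be the completion of $C_c^\infty(N)$ for the norm
$$\|f\|^2=\sum_j|\theta_j|\int|\mu|^s\,\|P_j\hat f(\cdot,\mu)\|_2^2\,d\mu .$$
This norm is equivalent to $\|L^{s/2}f\|_2$, so $H_\epsilon\subset L^{2\rho/\epsilon}(N)$ by [Fo].

By [Co, ACD], $\pi_\epsilon$ is uniformly bounded on $H_\epsilon$. It is unitary on $P$. It also preserves the Hermitian form obtained on replacing $|\theta_j|$ by $\theta_j$. Indeed, the intertwining operator, which is convolution by $R^{-\epsilon}$, acts on level $j$ as $C_\epsilon\theta_j^{-1}|\mu|^{-s}$ [Co; CH, §3]. Note that $\theta_0=1$ and that $\theta_j<0$ for $j\ge1$.

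Put $w=\pi_\epsilon(\sigma)$, so that $wf=R^{-\epsilon}f\circ\sigma$.

**Lemma 3.2.** $|\pi_\epsilon|+|\pi_\epsilon|^{-1}=2\|P_0wP_0\|$.

*Proof.* We have $|\pi_\epsilon|=\|w\|$. Let $\Theta=2P_0-1$. Since $w^*\Theta w=\Theta$ and $w^2=1$, the operator $U=\Theta w$ is self-adjoint, with $\|U^{\pm1}\|=\|w\|$. Relative to $P_0$, write $w=\begin{pmatrix}a&b\\-b^*&a'\end{pmatrix}$. Then $a^2=1+bb^*$ and $a'^2=1+b^*b$, so $\|a\|=\|a'\|$. Finally, $U+U^{-1}=2\operatorname{diag}(a,-a')$. $\square$

### 3.1. The inversion on level zero

Take $\mathfrak v=\mathbb H^{n-1}$ and $J_zv=zv$. Then $\mathfrak v_{\mathbb C}=\mathbb C^2\otimes E$ with $E=\mathbb C^{2n-2}$. Let $\ell_u\subset\mathbb C^2$ be the fixed line of $\Omega$ at $u\in S^2$.

The polynomials of degree $k$ in level $0$ form the space $\ell_u^k\otimes S^kE$, which lies in the irreducible $M$-module $S^k\mathbb C^2\otimes S^kE$. The sections of $\ell^k$ over $S^2$ contain the representations of $Sp(1)$ of spin $l=k/2+j$, $j\ge0$, once each. Thus the $M$-types of level $0$ are indexed by the pairs $(k,l)$, and each multiplicity space consists of functions of $|\mu|$. The operator $P_0wP_0$ acts on these multiplicity spaces.

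Fix $(k,l)$, a vector $0\ne p\in S^kE$, and a highest weight section $Y$ of spin $l$ and norm one in $L^2(S^2)$. We identify an $S^k\mathbb C^2$-valued function $\Phi(r,z)$ with the function $\langle v^{\otimes k},\Phi(r,z)\otimes p\rangle$ on $N$. By Schur's lemma, the inner product of $L^2(N)$ becomes a multiple of $\iint\langle\Phi,\Psi\rangle r^{m+k-1}dr\,dz$. Moreover,
$$w=(-1)^kR^{2-\epsilon}\mathcal K,\qquad\mathcal K\Phi=R^{-2-2k}(r+J_z)^{\otimes k}\,\Phi\circ\iota .$$

For $\operatorname{Re}\alpha>0$ and $r>0$, define
$$\Phi_\alpha(r,z)=\int_{\mathbb R^3}|\mu|^{\alpha-3}\,Y(\mu/|\mu|)\,e^{-r|\mu|+i\langle\mu,z\rangle}d\mu .$$
This function is homogeneous of degree $-\alpha$. Dyadic decomposition and integration by parts give $|\Phi_\alpha|\le CR^{-\operatorname{Re}\alpha}$, locally uniformly in $\alpha$.

The next lemma is a form of the classical conformal invariance of the massless field equations.

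**Lemma 3.3.** *Let $0<\operatorname{Re}\alpha<k+\frac12$, $\alpha'=k+2-\alpha$ and $j=l-k/2$. Then*
$$\mathcal K\Phi_\alpha=(-1)^j\,\frac{\Gamma(\alpha+j)}{\Gamma(\alpha'+j)}\,\Phi_{\alpha'} .$$

*Proof.* Regard $x=r+z\in\mathbb H$ as independent of $v$, and let $U(v,x)=\langle v^{\otimes k},\Phi_\alpha(x)\otimes p\rangle$. Then
$$x\mapsto U(v_0+xv_1,x)\ \text{ is harmonic for all }v_0,v_1\in\mathfrak v. \tag{3.1}$$
Indeed, the integrand at $\mu$ is holomorphic in $x$ for the complex structure given by left multiplication by $-\mu/|\mu|$.

The function attached to $\mathcal K\Phi_\alpha$ is $U'(v,x)=|x|^{-2}U(-x^{-1}v,x^{-1})$. It also satisfies (3.1), by the Kelvin transform in $\mathbb R^4$. Taking $v_1=0$ shows that $\mathcal K\Phi_\alpha$ is harmonic. It is homogeneous and $O(R^{-\operatorname{Re}\alpha'})$, with $\operatorname{Re}\alpha'>3/2$. Its Fourier transform in $z$ is therefore $|\mu|^{\alpha'-3}e^{-r|\mu|}Y'$ for some $Y'\in L^2(S^2;S^k\mathbb C^2)$.

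The part of (3.1) for $U'$ that is linear in $v_1$ says that the $v$-derivative of $\hat U'$ along $(1+\Omega)v_1$ vanishes. So $Y'$ is a section of $\ell^k$. By $Sp(1)$-equivariance, it is a multiple of $Y$.

To find the multiple, expand for $|z|<r$:
$$\Phi_\alpha=\sum_{h\ge0}\frac{\Gamma(\alpha+h)}{h!}\,r^{-\alpha-h}\int_{S^2}Y(u)\,(i\langle u,z\rangle)^h\,du .$$
Terms with $h<j$ vanish by the Clebsch–Gordan rule. The term $h=j$ does not, because $Y(u)$ is a multiple of the projection onto $\ell^k_u$ of $(u_1+iu_2)^jy_0$, where $y_0$ is a highest weight vector of $S^k\mathbb C^2$. Now compare the terms of degree $j$ in $z$. $\square$

Put $y_\alpha(\mu)=|\mu|^{\alpha-3}e^{-|\mu|}Y(\mu/|\mu|)$. For $\tau\in\mathbb R$ let
$$\alpha=\tfrac{k+\epsilon}2-i\tau,\qquad\alpha'=k+2-\alpha,\qquad\beta=\alpha+s,$$
and define
$$\gamma(\epsilon,\tau)=\frac{\Gamma(l+\frac\epsilon2-i\tau)}{\Gamma(l+2-\frac\epsilon2+i\tau)}\cdot\frac{2^{m+k}}{\Gamma(m+k)}\,\big\langle y_{\alpha'},(1-\Delta)^{1-\bar\epsilon/2}y_{\bar\beta}\big\rangle_{L^2(\mathbb R^3)} .$$
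The bar on $\epsilon$ is there for later use with complex $\epsilon$.

**Lemma 3.4.** $\|P_0wP_0\|=\sup_{k,l,\tau}|\gamma(\epsilon,\tau)|$.

*Proof.* For $\phi,\psi\in C_c^\infty(\mathbb R)$ let $\Phi=\int\phi\,\Phi_\alpha\,d\tau$ and $\Psi=\int\psi\,\Phi_{\bar\alpha}\,d\tau$. By the Mellin–Plancherel theorem, each family is dense in the multiplicity space, and their norms are $C\|\phi\|_2$ and $C\|\psi\|_2$.

The inner product of $H_\epsilon$ against $\Psi$ is a multiple of the $L^2(N)$ pairing against $\int\psi\,\Phi_{\bar\beta}\,d\tau$. On $N$, the latter function is bounded by $R^{\epsilon/2-\rho}$ times a rapidly decreasing function of $\log R$. So it belongs to the dual of $L^{2\rho/\epsilon}$, and the pairing is valid on all of $H_\epsilon$.

Integrate first in $z$, using homogeneity to reduce to $r=1$. The remaining integral in $r$ is a Fourier inversion in $\log r$. It gives $\langle w\Phi,\Psi\rangle=C^2\int\gamma'\phi\bar\psi\,d\tau$, where
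$$\gamma'=\frac{\int\langle w\Phi_\alpha,\Phi_{\bar\beta}\rangle(1,z)\,dz}{\int\langle\Phi_{\bar\alpha},\Phi_{\bar\beta}\rangle(1,z)\,dz}. \tag{3.2}$$
By Parseval's formula, the denominator is $(2\pi)^3\,2^{-m-k}\,\Gamma(m+k)$. Apply Lemma 3.3 and Parseval's formula to the numerator, noting that $R^2=1+|z|^2$ at $r=1$. This gives $\gamma'=(-1)^{k+j}\gamma$. $\square$

### 3.2. The limit at the trivial representation

**Lemma 3.5.** $\limsup_{\epsilon\downarrow0}\,\sup_{k,l,\tau}|\gamma(\epsilon,\tau)|\le2n-1$.

*Proof.* *The value at $\epsilon=0$.* Let $\mathbf T=\mathbf L+\mathbf S$ be the total, orbital and spin generators of $Sp(1)$ on $L^2(S^2;S^k\mathbb C^2)$. The operators $\mathbf T$ preserve the sections of $\ell^k$. The compression of $\mathbf S$ to $\ell^k_u$ is $\pm\frac k2u$, and $u\cdot\mathbf L=0$. Hence $\langle\mathbf S\cdot\mathbf TY,Y\rangle=k^2/4$, and so
$$\langle\mathbf L^2Y,Y\rangle=l(l+1)+\tfrac k2-\tfrac{k^2}4 .$$
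With $b=k/2+i\tau$, we have away from the origin
$$(1-\Delta)y_{\alpha'}=|\mu|^{b-3}e^{-|\mu|}\big(\mathbf L^2-b(b-1)+2b|\mu|\big)Y .$$
Pair this with $y_{\bar\beta}$, and put $Z=l(l+1)+\tau^2$. For $Z>0$ we obtain
$$\gamma(0,\tau)=\frac{\Gamma(l-i\tau)}{\Gamma(l+2+i\tau)}\,\big(Z+nk+(2n-1)i\tau\big). \tag{3.3}$$
The first factor has modulus $|Z+i\tau|^{-1}$. Since $Z\ge3k/4$ and $n\ge3$, we have $nk\le(2n-2)Z$. Therefore $|\gamma(0,\tau)|\le2n-1$.

*A uniform bound.* The function
$$\tilde\gamma=\gamma\cdot\frac{l+\epsilon/2-i\tau}{l+1+\epsilon/2-i\tau}$$
is holomorphic in $\epsilon$ for $|\epsilon|<\frac12$. We claim that it is bounded there, uniformly in $k,l,\tau$. Put $\epsilon'=\operatorname{Re}\epsilon$ and $D=1+l+|\tau|$.

By Stirling's formula, the first quotient in $\gamma$, multiplied by the extra factor in $\tilde\gamma$, is $O(D^{\epsilon'-2})$. Next, $\|y_\zeta\|_2^2=2^{-a}\Gamma(a)$ with $a=2\operatorname{Re}\zeta-3$. Hence
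$$\frac{2^{m+k}}{\Gamma(m+k)}\,\|y_{\alpha'}\|_2\,\|y_{\bar\beta}\|_2=O\big((1+k)^{2-\epsilon'}\big).$$

The section $Y$ involves only spherical harmonics of degree at most $2l$. So
$$(1-\Delta)^2y_{\bar\beta}=\sum_{h=2}^4|\mu|^{\bar\beta-3-h}e^{-|\mu|}Y_h,\qquad\|Y_h\|_{L^2(S^2)}=O(D^h).$$
As $m\ge4$, the $h$th term has norm $O\big((D/(1+k))^h\big)\|y_{\bar\beta}\|_2$. Since $D/(1+k)\ge\frac12$, interpolation gives
$$\|(1-\Delta)^{1-\bar\epsilon/2}y_{\bar\beta}\|_2=O\big((D/(1+k))^{2-\epsilon'}\big)\,\|y_{\bar\beta}\|_2 .$$
The claim follows from the Cauchy–Schwarz inequality.

*Conclusion.* By Cauchy's estimate, $\tilde\gamma(\epsilon,\tau)-\tilde\gamma(0,\tau)=O(\epsilon)$ uniformly. Fix $0<\delta<\frac12$. Then $|\gamma|\le2n-1+C_\delta\epsilon$ whenever $l+|\tau|\ge\delta$.

In the remaining region $k=l=0$ and $|\tau|<\delta$. Here $w\Phi_{\epsilon/2}=\Phi_{\epsilon/2}$ by homogeneity, so $\gamma(\epsilon,0)=1$ by (3.2). The function $\tilde\gamma$ is smooth near $(0,0)$, so with (3.3) we get
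$$\tilde\gamma=\tfrac\epsilon2+(2n-1)i\tau+O(\epsilon^2+\tau^2).$$
Hence $|\gamma|\le2n-1+C(\epsilon+\delta)$ in this region. Let $\epsilon\to0$ and then $\delta\to0$. $\square$

*Proof of Theorem 3.1.* By Lemmas 3.2, 3.4 and 3.5, we have $|\pi_\epsilon|\le c$ for small $\epsilon$. Dilations tend weakly to zero on $H_\epsilon$, and $\pi_\epsilon|_K$ is similar to a unitary representation. Since $G=KAK$, each $\pi_\epsilon$ is mixing.

Let $\omega_x$ be the visual probability measure of $x\in X$ on $\partial X$. Averaging a nonnegative test function over $K$ gives a nonzero $K$-fixed vector in $H_\epsilon$. It is an eigenvector of $\pi_\epsilon(\nu)$ with eigenvalue $\int(d\omega_{go}/d\omega_o)^{\epsilon/2\rho}d\nu(g)$, which tends to $1$. By Lemma 2.1, a direct sum $\bigoplus_i\pi_{\epsilon_i}$ with small $\epsilon_i\to0$ has almost invariant vectors. $\square$

## 4. Property $(T)_c$ for $F_{4(-20)}$

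In this section $G=F_{4(-20)}$, so $m=4$, $q=7$ and $\rho=11$.

**Theorem 4.1.** *The group $F_{4(-20)}$ has property $(T)_{50}$.*

Suppose that $\pi$ has almost invariant vectors, has no nonzero invariant vector, and satisfies $|\pi|\le c$. We shall show that $c>50$. We first turn $\pi$ into a weighted norm on the levels, and then test $\sigma$ on functions of degree one in $v$.

### 4.1. A norm on the boundary

Let $\mathcal D$ be the space of smooth densities on $\partial X$, and $\mathcal D_0$ the subspace of total mass zero. The derivatives of $x\mapsto\omega_x$ at $o$ span an irreducible $K$-module $\mathcal P\subset\mathcal D_0$, which has multiplicity one in $\mathcal D$. The next proof adapts the usual construction of harmonic cocycles for unitary representations, as in [Sh].

**Lemma 4.2.** *There is a continuous positive semidefinite Hermitian form $h$ on $\mathcal D_0$ which is $P$-invariant, is nonzero on $\mathcal P$, and satisfies $h(gu)\le c^2h(u)$ for all $g\in G$. Here $h(u)=h(u,u)$.*

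*Proof.* Let $T=\pi(\nu)$. By Lemma 2.1, $1-T$ is injective. By the mean ergodic theorem, its range is dense. It is not bounded below, so there are $v_i\ne0$ with $\|(1-T)^2v_i\|=o(\|(1-T)v_i\|)$.

Normalize so that $\sup_{g\in\operatorname{supp}\nu}\|\pi(g)v_i-v_i\|=1$. The vectors $y_i=(1-T)v_i$ are then bounded, and $\pi(g)y_i-y_i\to0$ locally uniformly by Lemma 2.1. The maps
$$F_i(gK)=\pi(g)Tv_i-Tv_i$$
are uniformly Lipschitz, since $\nu$ is smooth. Their supremum norms on $\operatorname{supp}\nu$ tend to $1$. In an ultrapower $H$ we obtain a nonconstant Lipschitz map $F:X\to H$ with $F(o)=0$ and
$$F(gx)-F(gy)=\pi(g)(F(x)-F(y)).$$

We show that $F$ is harmonic. Let $\nu'$ be a compactly supported $K$-bi-invariant probability measure. The vector $y'=\int F(gK)\,d\nu'(g)$ is represented by $(\pi(\nu')-1)Tv_i$. Since $\pi(\nu')$ commutes with $T$, applying $1-T$ to this sequence gives $(\pi(\nu')-1)Ty_i\to0$. So $y'$ is $G$-fixed by Lemma 2.1.

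Suppose $y'\ne0$. Among the functionals $\eta$ with $\eta(y')=1$, take the one that is minimal for an invariant uniformly convex norm. It is $G$-invariant, so $g\mapsto\eta(F(gK))$ is a nonzero homomorphism $G\to\mathbb C$. This is impossible. Hence $y'=0$, and by equivariance $F$ has the mean value property everywhere.

The Poisson transform is a bijection from distributions on $\partial X$ onto harmonic functions of at most exponential growth [BS]. Apply this to the functions $\eta\circ F$, $\eta\in H^*$, and use the closed graph theorem. We obtain a continuous linear map $\beta:\mathcal D\to H$ with $\beta(\omega_x)=F(x)$. The differences $\omega_x-\omega_y$ span a dense subspace of $\mathcal D_0$, so $\beta$ is equivariant on $\mathcal D_0$. It is nonzero on $\mathcal P$, since otherwise $dF$ would vanish at $o$, and hence everywhere.

Let $h_0(u)=\|\beta u\|^2$, and average $h_0$ over $P$ with an invariant mean. The resulting form $h$ satisfies $c^{-2}h_0\le h\le c^2h_0$. Finally, $h_0(pgu)=h_0(pgp^{-1}\cdot pu)\le c^2h_0(pu)$ for $p\in P$, which gives $h(gu)\le c^2h(u)$. $\square$

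Call a function $f$ on $N$ *admissible* if $\operatorname{ess\,sup}_v\int|\hat f(v,\mu)|\,d\mu<\infty$ and $\hat f$ is square integrable on $\mathfrak v\times C$ for each compact $C\subset\mathfrak z\setminus\{0\}$.

**Lemma 4.3.** *There are weights $x_j\in(0,\infty]$, with $x_0<\infty$, such that*
$$\|f\|_*^2=\sum_jx_j\int|\mu|^{11}\,\|P_j\hat f(\cdot,\mu)\|_2^2\,d\mu\qquad(\infty\cdot0=0)$$
*satisfies $\|f\circ\sigma\|_*\le c\|f\|_*$ whenever $f$ and $f\circ\sigma$ are admissible.*

*Proof.* Regard Schwartz functions on $N$ as elements of $\mathcal D$. Let $\mathcal S_0\subset\mathcal D_0$ consist of those whose Fourier support in $\mu$ is a compact subset of $\mathfrak z\setminus\{0\}$.

The form $h(\Delta_zu,\Delta_zu')$ on the Schwartz space is continuous and left-invariant. It is therefore given by right convolution with a tempered distribution $\kappa$, which is $M$-invariant and homogeneous. Since $MA$ is transitive on $\mathfrak z\setminus\{0\}$, the transform $\hat\kappa(\cdot,\mu)$ depends smoothly on $\mu\ne0$. It is radial in $v$, because the stabilizer of $\mu$ is transitive on spheres. So it acts as a scalar on each level. By homogeneity,
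$$h(u)=\sum_jx_j^{-1}\int|\mu|^{-11}\,\|P_j\hat u(\cdot,\mu)\|_2^2\,d\mu\qquad(u\in\mathcal S_0)$$
for some $x_j\in(0,\infty]$.

Suppose $x_0=\infty$. Take $\hat u=\chi(\mu)e^{-r|\mu|}$ with $0\ne\chi\in C_c^\infty(\mathfrak z\setminus\{0\})$ and $\chi\ge0$. Then $h(u)=0$. The visual measures along $Ao$ have densities proportional to $t^{11}((t+r)^2+|z|^2)^{-11}$. Differentiating at $t=1$ shows that $(1-2f_0)\omega_o\in\mathcal P$, where
$$f_0=\frac{1+r}{(1+r)^2+|z|^2}.$$
Since $\hat f_0>0$, we have $\int f_0u\ne0$. So $u$ has a nonzero component in $\mathcal P$. The null space of $h$ is closed and $G$-invariant, so it contains $\mathcal P$. This contradicts Lemma 4.2. Hence $x_0<\infty$.

Normalize the Haar measure of $N$ so that Parseval's formula has constant one. For admissible $f$, the quantity $\|f\|_*$ is then the least constant such that
$$\Big|\int f\bar u\,\Big|\le\|f\|_*\,h(u)^{1/2} \tag{4.1}$$
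for all $u\in\mathcal S_0$.

We extend (4.1) to $u\in\mathcal D_0$. Let $\hat u_\chi=\chi\hat u$, where $\chi\in C_c^\infty(\mathfrak z\setminus\{0\})$ and $0\le\chi\le1$. At infinity $\partial_v^a\partial_z^bu=O(R^{-22-|b|})$, and all moments of $\check\chi$ vanish. Hence $u_\chi\in\mathcal S_0$. It is an integral of central translates of $u$, and this integral converges in $\mathcal D_0$ because the translates grow polynomially. The centre of $N$ acts unitarily for $h$, so the spectral theorem gives $h(u_\chi)\le h(u)$. Letting $\chi\uparrow1$ gives (4.1) for $u$, by dominated convergence.

Now apply (4.1) to $\sigma u$ with $u\in\mathcal S_0$, and use $h(\sigma u)\le c^2h(u)$. $\square$

### 4.2. The inversion in degree one

For polynomials $g_0,g_1$ in the variable $t=2r|\mu|$, and for $\operatorname{Re}\alpha>0$, define the matrix-valued function
$$[g_0,g_1]_\alpha(r,z)=\int_{\mathbb R^7}|\mu|^{\alpha-7}\big(g_0(t)+g_1(t)\Omega\big)e^{-r|\mu|+i\langle\mu,z\rangle}d\mu .$$
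Multiplication by $z$ corresponds to $i\nabla_\mu$. Hence, for $\operatorname{Re}\alpha>1$,
$$(r\mp J_z)[1,\pm1]_\alpha=[\alpha-1,\pm(\alpha-7)]_{\alpha-1}. \tag{4.2}$$
Similarly, $R^2$ corresponds to $r^2-\Delta_\mu$. For $\operatorname{Re}\alpha>2$, multiplication by $R^2$ lowers $\alpha$ by $2$ and acts on $g_0$ and $g_1$ by
$$t^p\mapsto\big(\kappa-b(b-1)\big)t^p+b\,t^{p+1},\qquad b=\alpha-4+p. \tag{4.3}$$
Here $\kappa=6$ for $g_0$ and $\kappa=12$ for $g_1$.

Fix a unit vector $e\in\mathfrak v$. If $f=\langle v,\Phi e\rangle$, then
$$f\circ\sigma=-\langle v,(\mathcal W\Phi)e\rangle,\qquad\mathcal W\Phi=R^{-2}(r+J_z)\,\Phi\circ\iota .$$
Put $U^\pm_\alpha=[1,\pm1]_\alpha/\Gamma(\alpha)$. For $\operatorname{Re}\alpha=\frac12$, define $E_0,\dots,E_6$ by
$$E_{2p}(\alpha)=R^{2p}\,U^+_{\alpha+2p},\qquad E_{2p+1}(\alpha)=R^{2p}(r+J_z)\,U^-_{\alpha+2p+1}.$$

**Lemma 4.4.** $\mathcal WE_j(\alpha)=E_{6-j}(1-\alpha)$ *for $0\le j\le6$.*

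*Proof.* The functions $[1,0]_\alpha$ and $[0,1]_\alpha$ are harmonic on the half-space of $\mathbb R^8$. They have the forms $a(r,|z|^2)$ and $a(r,|z|^2)J_z$, and such harmonic functions are determined by $a(r,0)$. Up to constants independent of $\alpha$, the values $a(r,0)$ are $\Gamma(\alpha)r^{-\alpha}$ and $\Gamma(\alpha+1)r^{-\alpha-1}$.

The Kelvin transform in $\mathbb R^8$ therefore gives, for $0<\operatorname{Re}\alpha<6$,
$$[1,\pm1]_\alpha\circ\iota=\frac{\Gamma(\alpha)}{\Gamma(7-\alpha)}\,R^6\,[6-\alpha,\mp\alpha]_{6-\alpha}.$$
By (4.2), this says that $U^\pm_\alpha\circ\iota=R^6(r\mp J_z)U^\pm_{7-\alpha}$. The lemma follows for $j\le5$. The case $j=6$ follows from $\mathcal W^2=1$. $\square$

Let $V$ be the space of pairs of polynomials with basis
$$a_j=(\mathsf L_j,\mathsf L_j)\quad(0\le j\le3),\qquad b_j=(\mathsf L_j,-\mathsf L_j)\quad(0\le j\le2).$$
By Subsection 2.2, $a_j$ gives functions of level $j$, and $b_j$ gives functions of level $j+1$. By (4.2) and (4.3), we have $\Gamma(\frac12)E_j(\alpha)=[e_j(\alpha)]_\alpha$, where $e_j(\alpha)\in V$ is smooth in $\alpha$. At $\alpha=\frac12$ these two rules give
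$$\begin{aligned}
e_0&=(1,\ 1),\qquad e_1=(1,\ 11),\qquad e_2=(3-2t,\ 11-2t),\\
5e_3&=(15-10t,\ 77-14t),\\
105e_4&=(225-108t-4t^2,\ 1617-204t-4t^2),\\
315e_5&=(675-324t-12t^2,\ 1617-204t-4t^2),\\
10395e_6&=(2025+3438t+1044t^2+120t^3,\ 53361+13518t+1908t^2+120t^3).
\end{aligned}$$
We convert to the Laguerre basis by means of
$$t=5-\mathsf L_1,\qquad t^2=30-12\mathsf L_1+2\mathsf L_2,\qquad t^3=210-126\mathsf L_1+42\mathsf L_2-6\mathsf L_3 .$$

| | $a_0$ | $b_0$ | $a_1$ | $b_1$ | $a_2$ | $b_2$ | $a_3$ |
|---|---|---|---|---|---|---|---|
| $e_0$ | 1 | | | | | | |
| $e_1$ | 6 | −5 | | | | | |
| $e_2$ | −3 | −4 | 2 | | | | |
| $5e_3$ | −14 | −21 | 12 | −2 | | | |
| $105e_4$ | 21 | −456 | 204 | −48 | −8 | | |
| $315e_5$ | −414 | −891 | 360 | 108 | −16 | −8 | |
| $1155e_6$ | 15507 | −7092 | −4590 | 1136 | 888 | −96 | −80 |

In particular, the $e_j(\alpha)$ form a basis of $V$ for $\alpha$ near $\frac12$. Let $W$ be the involution of $V$ with $We_j=e_{6-j}$. As a check on the table, $W$ preserves the diagonal form with entries $(3,-8,-40,180,540,-5400,-12600)$, which comes from the intertwining operator. The proof does not use this fact.

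*Proof of Theorem 4.1.* For $\phi\in C_c^\infty(\mathbb R;V)$ supported near $0$, put
$$f_\phi=\int\big\langle v,[\phi(\tau)]_{1/2+i\tau}\,e\big\rangle\,d\tau .$$
This function is admissible. By Lemma 4.4, $f_\phi\circ\sigma=-f_\psi$, where $\psi(-\tau)=W_\tau\phi(\tau)$ for a smooth family of matrices with $W_0=W$.

The Laguerre polynomials are orthogonal, and so are $(1+\Omega)e$ and $(1-\Omega)e$. Integration in $v$ contributes the factor $|\mu|^{-5}$. The total power of $|\mu|$ in $\|f_\phi\|_*^2$, in polar coordinates, is then $11-13-5+6=-1$. So the Mellin–Plancherel theorem gives
$$\|f_\phi\|_*^2=\int\|\phi(\tau)\|_V^2\,d\tau .$$
Here $\|\cdot\|_V^2$ is diagonal in the basis $a_j,b_j$, with weights that are positive multiples of $x_j$ and $x_{j+1}$ respectively.

Concentrating $\phi$ at $0$ in Lemma 4.3 gives $\|W\xi\|_V\le c\|\xi\|_V$ for all $\xi\in V$. Since $x_0<\infty$ and $Wa_0=e_6$ has no zero coordinate, all seven weights are finite.

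Let $\Theta$ be $+1$ on $V_+=\operatorname{span}(a_0,b_1,a_2)$ and $-1$ on the other basis vectors. It is an isometry. So $\Theta W$ and its inverse $W\Theta$ have norm at most $c$. The operator $\frac12(\Theta W+W\Theta)$ preserves $V_+$, and its restriction $S$ is the compression of $W$ to $V_+$. From the table,
$$a_0=e_0,\qquad10b_1=38e_0-3e_1+30e_2-25e_3,$$
$$8a_2=87e_0+24e_1-42e_2+120e_3-105e_4 .$$
Replacing $e_j$ by $e_{6-j}$, we obtain in the basis $(a_0,b_1,a_2)$
$$S=\frac1{1155}\begin{pmatrix}15507&68160&159840\\1136&3769&9384\\888&3128&9943\end{pmatrix}.$$

For $\xi=(123,8,7)^T$ we have $1155\,S\xi=(3571521,\,235568,\,203849)^T$. So $S\xi>25.1\,\xi$ in every coordinate. By the Perron–Frobenius theorem, $S$ has a real eigenvalue greater than $25.1$.

Hence $\Theta W$ has an eigenvalue $\zeta$ with $\zeta+\zeta^{-1}>50.2$. Both $\zeta$ and $\zeta^{-1}$ are positive and at most $c$. Therefore $c>50$. $\square$

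**Remark 4.5.** It is stated in [Ve] that $c_{ub}(G)\le\Lambda_{cb}(G)$ for $G=Sp(n,1)$ and $F_{4(-20)}$. The argument there invokes [Do] for spherical representations whose bounds approach $\Lambda_{cb}(G)$. This is incompatible with Theorem 4.1. Here is a short independent reason why such representations cannot exist.

Let $|\pi|\le c$, and suppose that $E=\int_K\pi(k)\,dk$ has rank one, with spherical function $\varphi$. After averaging the inner product over $P$, which preserves the bound $c$, we may assume that $\pi|_P$ is unitary. Since $G=PK$, the completely bounded multiplier norm of $\varphi$ is at most $\|E\|$. The variance identity on $K$ gives
$$\|E\|^2+c^{-2}(\|E\|-1)^2\le c^2 .$$
As $\varphi\to1$ through functions vanishing at infinity, the lower limit of the multiplier norms is at least $\Lambda_{cb}(G)>1$ [HK]. So $c$ cannot tend to $\Lambda_{cb}(G)$.

The general results (V1) and (V2) do not involve these representations.

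## 5. Von Neumann algebras of lattices

### 5.1. Application to embeddings

Let $\Gamma$ be a lattice in $F_{4(-20)}$. Let $\Gamma'$ be a discrete subgroup of $Sp(n,1)$ or $PSp(n,1)$, where $3\le n\le13$. Suppose that $\Gamma'$ acts by trace-preserving automorphisms on a tracial von Neumann algebra $B$ with separable predual. We write elements of $\mathcal M=B\rtimes\Gamma'$ as $x=\sum_gx(g)\lambda_g$ with $x(g)\in B$.

**Theorem 5.1.** *Let $p\in\mathcal M$ be a nonzero projection, and let $\gamma\mapsto u_\gamma$ be a homomorphism from $\Gamma$ to the unitary group of $p\mathcal Mp$. Then there is a finite set $F\subset\Gamma'$ with*
$$\inf_{\gamma\in\Gamma}\sum_{g\in F}\|u_\gamma(g)\|_2^2>0 .$$

The proof is a one-sided version of the induction arguments of [Ba, Ve].

*Proof.* Since $25+2\sqrt{156}<50$, Theorem 3.1 gives a mixing representation $(\pi,H)$ of $\Gamma'$ with $|\pi|\le c<50$ and with almost invariant unit vectors $\xi_i$.

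On $L^2(\mathcal M)\otimes H$, define $D(b\lambda_g\otimes\xi)=b\lambda_g\otimes\pi(g)\xi$. Let $\|\cdot\|_{(1)}$ be the usual norm, and put $\|y\|_{(2)}=\|D^{-1}y\|_{(1)}$. Each of these norms is at most $c$ times the other.

For $x\in\mathcal M$, let $\mathcal R(x)$ be right multiplication by $x$, and let $\mathcal L(x)=D(x\otimes1)D^{-1}$. Then $\mathcal L(b\lambda_g)=b\lambda_g\otimes\pi(g)$, so $\mathcal L$ and $\mathcal R$ commute by normality. For $\|x\|\le1$, the operator $\mathcal R(x)$ is contractive for $\|\cdot\|_{(1)}$, and $\mathcal L(x)$ is contractive for $\|\cdot\|_{(2)}$.

Hence $\hat\pi(\gamma)=\mathcal L(u_\gamma)\mathcal R(u_\gamma^*)$ satisfies
$$\|\hat\pi(\gamma)y\|_{(1)}\le c\|y\|_{(2)},\qquad\|\hat\pi(\gamma)y\|_{(2)}\le c\|y\|_{(1)} .$$
Give the range of the idempotent $\hat\pi(e)$ the Hilbert norm $(\|y\|_{(1)}^2+\|y\|_{(2)}^2)^{1/2}$. Then $\hat\pi$ is a representation of $\Gamma$ on this space with $|\hat\pi|\le c$.

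For $x\in\mathcal M$ we have
$$\|\mathcal L(x)(1\otimes\xi_i)-x\otimes\xi_i\|_{(1)}^2=\sum_g\|x(g)\|_2^2\,\|\pi(g)\xi_i-\xi_i\|^2\to0 .$$
So $\hat\pi(\gamma)(1\otimes\xi_i)-p\otimes\xi_i\to0$ for each $\gamma$, and $\hat\pi$ has almost invariant vectors. By Theorem 4.1 and (V1), it has a nonzero invariant vector.

Suppose the conclusion fails. Then there are $\gamma_j\in\Gamma$ with $\|u_{\gamma_j}(g)\|_2\to0$ for every $g\in\Gamma'$. For $x,y\in\mathcal M$ and $\xi,\eta\in H$,
$$\big|\langle\hat\pi(\gamma_j)(x\otimes\xi),y\otimes\eta\rangle_{(1)}\big|^2\le\|x\|^2\|y\|^2\sum_g\|u_{\gamma_j}(g)\|_2^2\,|\langle\pi(g)\xi,\eta\rangle|^2 .$$
The right side tends to $0$ because $\pi$ is mixing. Thus $\hat\pi(\gamma_j)\to0$ weakly, which contradicts the existence of an invariant vector. $\square$

**Corollary 5.2.** *If $B$ is amenable, then $\mathrm{VN}(\Gamma)$ is not isomorphic to a von Neumann subalgebra of a corner of $B\rtimes\Gamma'$. In particular, it embeds neither into $M_k(\mathbb C)\otimes\mathrm{VN}(\Gamma')$ nor into $L^\infty(Y)\rtimes\Gamma'$ for a measure-preserving action on a standard probability space $Y$.*

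*Proof.* Given such an embedding, Theorem 5.1 and Popa's intertwining theorem [Po, §2] embed a nonzero corner of $\mathrm{VN}(\Gamma)$ into a corner of $B$. That corner of $\mathrm{VN}(\Gamma)$ would be amenable. But $\mathrm{VN}(\Gamma)$ is a nonamenable factor. $\square$

For $n=12$ and $n=13$, the constant $\Lambda_{cb}$ excludes embeddings of lattice algebras in the opposite direction. So in these two cases neither algebra embeds into the other.

### 5.2. Application to von Neumann equivalence

Two countable groups are von Neumann equivalent if they have commuting trace-preserving actions on a semifinite von Neumann algebra, each with a fundamental domain of finite trace [IPR].

**Theorem 5.3.** *Let $\Gamma_1$ and $\Gamma_2$ be lattices in connected noncompact simple Lie groups $G_1$ and $G_2$ with finite centre. Suppose that $G_1$ has real rank one and property (T). Then $\Gamma_1$ and $\Gamma_2$ are von Neumann equivalent if and only if $G_1$ and $G_2$ are locally isomorphic.*

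*Proof.* If $G_1$ and $G_2$ are locally isomorphic, then the lattices are measure equivalent. So they are von Neumann equivalent by [IPR].

Conversely, von Neumann equivalence gives $\Lambda_{cb}(\Gamma_1)=\Lambda_{cb}(\Gamma_2)$ by [Is]. This constant is infinite in higher rank [Ha]. In rank one it is $1$ for $SO(n,1)$ and $SU(n,1)$, $2n-1$ for $Sp(n,1)$, and $21$ for $F_{4(-20)}$ [CH]. So $G_1$ and $G_2$ are locally isomorphic, unless they are locally $Sp(11,1)$ and $F_{4(-20)}$ in some order.

In that case, Theorems 3.1 and 4.1 together with (V1) show that one lattice has $c_{ub}<42$ and the other has $c_{ub}\ge50$. This contradicts (V2). $\square$
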